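\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\BZ}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tp}{^{\mathsf T}}
\newcommand{\cW}{c_{\mathrm W}}
\newcommand{\IL}{I^{\mathrm L}}
\newcommand{\IW}{I^{\mathrm W}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\const}{const}

\title{Wigner crystal and Laughlin state\\ at low filling factor}
\author{Claude}
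\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider fermions or bosons with Coulomb repulsion in the lowest Landau level, in the thermodynamic limit. We prove that the series of Laughlin states comes to an end: at every sufficiently small filling factor $\nu$, the energy of Laughlin's function exceeds the ground state energy by at least a constant times $\nu^{3/2}e^2/\ell$ per particle. This remains true when any number of quasi-holes is inserted, at any positions. We also identify what takes its place. As $\nu\to0$, ground states converge locally to the triangular lattice, and their energy and pair correlations are, to first order in the quantum fluctuations, those predicted by Lam and Girvin in 1984. The proof combines the universal optimality of the triangular lattice with a Cram\'er--Rao inequality for conditioned wave functions. Long-range order at fixed $\nu$ remains open.
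\end{abstract}

\tableofcontents

\section{Introduction}

This article is about particles in the lowest Landau level that repel each other with the Coulomb force. At filling factor $\nu=1/p$, Laughlin~\cite{lau} proposed an approximate ground state which, for $p=3$ and $p=5$, explains the fractional Hall effect. It has been believed ever since that his function is the wrong answer for large $p$, and that the ground state is then a Wigner crystal.

Our starting point is the work of Jansen~\cite{jan}, which extends~\cite{jls} and shows that Laughlin's state on a cylinder is periodic along the axis, for every $p$ and every radius. As noted there, the cylinder lies between one-dimensional jellium and planar jellium, and it is the planar system that is expected to crystallize at low filling. The axial period is present for all $p$, so it cannot tell a liquid from a crystal. Here we let both dimensions of the sample grow, and we compare the trial function with the true ground state.

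The evidence for the end of the Laughlin series comes from comparing trial states. Maki and Zotos~\cite{mz} studied a crystal of uncorrelated Gaussian orbitals. Lam and Girvin~\cite{lg} added the zero-point motion of the magnetophonons and found the energy per particle
\begin{equation}\label{eq:lg}
 \bigl(-0.782133\,\nu^{1/2}+0.2410\,\nu^{3/2}+\cdots\bigr)\,e^2/\ell,
\end{equation}
where $\ell$ is the magnetic length. Comparing with Monte Carlo energies for Laughlin's function~\cite{lwm}, they placed the transition near $\nu=1/7$. Crystals with a Laughlin--Jastrow factor were introduced in~\cite{yf}. These computations do not bound the ground state energy from below, and they do not control Laughlin's function for large $p$.

On the rigorous side, there is now a proof of the spectral gap above Laughlin's state at $\nu=1/3$ for Haldane's model interaction~\cite{oai-gap}, and of a fluid phase of the planar plasma at high temperature~\cite{bl}. At the other extreme, the classical problem has been solved. The triangular lattice minimizes every Gaussian energy~\cite{oai}, as conjectured in~\cite{ck}, and therefore the Coulomb energy~\cite{ps}. For uniqueness and rigidity see~\cite{fp,ms}, and for the related mean-field problem of rotating bosons see~\cite{ds}. The classical limit of electrons in a strong field was studied for quantum dots in~\cite{lsy}. The classical theorem gives the first term of~\eqref{eq:lg}. It does not decide between Laughlin's function and the crystal, since Laughlin's function is expected to reproduce that term too. The decision falls at the next order, where we know of no earlier lower bound in the thermodynamic limit. \\

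Our main results are as follows. Both terms of~\eqref{eq:lg} are exact. As $\nu\to0$, ground states converge locally to the triangular lattice, and their pair correlations are those of the Lam--Girvin state to first order. Laughlin's function has a strictly larger second coefficient. So does every function obtained from a Laughlin function by inserting quasi-holes at fixed positions. Thus none of these states has the right energy per particle once $\nu$ is small enough.

We should say what is not proven. The crystalline order that we obtain holds on every fixed multiple of the lattice spacing, in the limit $\nu\to0$. We do not obtain long-range order, or the absence of a spectral gap, at a fixed $\nu$. The threshold for $\nu$ is not explicit. Jain and Moore--Read states are not covered by our comparison theorem. \\

The proof rests on two observations. First, a configuration that is close to a lattice inside some square can be relaxed there by one Newton step. The relaxed configuration still obeys the classical lower bound. This bounds the excess energy from below by a quadratic form in the \emph{forces}. We do not need to know how rare defects are, or how much they cost, as long as their density tends to zero.

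Second, when the particles outside the square are frozen, the wave function of the remaining ones is still in the lowest Landau level. The Cram\'er--Rao inequality bounds the fluctuations of the forces from below in terms of a Fisher information matrix $I$. Analyticity fixes the part of $I$ that is invariant under quarter turns; this is a matrix form of an identity of Carlen~\cite{car}. Optimizing over the other part gives~\eqref{eq:lg}. For Laughlin's function there is nothing left to optimize, because the plasma analogy prescribes the other part. It prescribes too much shear: transverse displacements of wave vector $k$ have variance of order $|k|^{-2}$ instead of $|k|^{-1/2}$. \\

Sect.~\ref{sec:results} contains the precise statements. Sect.~\ref{sec:classical} treats the classical energy and proves local order. Sect.~\ref{sec:fisher} introduces the Fisher matrix, and Sect.~\ref{sec:lower} uses it to prove the lower bounds. In Sect.~\ref{sec:upper} we construct the trial state and complete the proofs.

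\section{Main results}\label{sec:results}

We choose units in which the particle density and the charge are one, and we identify $z\in\C$ with $x\in\R^2$. Fix a lattice $\Lambda$ of covolume one and let $\T_N=\R^2/\sqrt N\Lambda$. When $\Lambda$ is rectangular, $\T_N$ is a thick cylinder whose ends have been glued together. The filling factor $\nu>0$ is rational, $N$ runs through the integers for which the flux $N/\nu$ is an integer, and the magnetic length is given by
\[
 \ell^2=\frac{\nu}{2\pi}.
\]
A \emph{state} is a normalized function
\[
 \Psi(z_1,\ldots,z_N)=f(z_1,\ldots,z_N)\exp\Bigl(-\frac1{4\ell^2}\sum_j|z_j|^2\Bigr),\qquad f\text{ entire},
\]
which in each variable is invariant, up to fixed phases, under the magnetic translations by $\sqrt N\Lambda$. It is antisymmetric for fermions and symmetric for bosons; all results hold in both cases. We write $\la\cdot\ra$ for expectations with respect to the probability density $|\Psi|^2$ on $\T_N^N$. A \emph{low filling sequence} is a sequence of states along which $\nu\to0$ and $N\to\infty$, at any relative speed. We omit the index of the sequence.

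Let $g_\alpha(x)=\exp(-\pi\alpha|x|^2)$, so that $|x|^{-1}=\int_0^\infty g_\alpha(x)\alpha^{-1/2}\dd\alpha$. For $X=(x_1,\ldots,x_N)$ put
\[
 \E_\alpha(X)=\frac1N\sideset{}{'}\sum_{i,j,\lambda}g_\alpha(x_i-x_j+\lambda),
\]
where $\lambda\in\sqrt N\Lambda$ and the terms with $i=j$, $\lambda=0$ are left out. The Coulomb energy in a neutralizing background is
\begin{equation}\label{eq:V}
 V(X)=\frac N2\int_0^\infty\Bigl(\E_\alpha(X)-\frac1\alpha\Bigr)\frac{\dd\alpha}{\sqrt\alpha}
 =\sum_{i<j}G_N(x_i-x_j)+\const.
\end{equation}
Here $G_N$ is the periodic version of $|x|^{-1}$ with mean zero, and the constant is the usual interaction of the particles with their own images. The ground state energy $E_N(\nu)$ is the minimum of $\la V\ra$ over all states.

Let $\A$ be the triangular lattice of covolume one. Its spacing is $d=(4/3)^{1/4}$. Its Brillouin zone $\BZ$, the Voronoi cell of the dual lattice $\A^*$, has area one. The classical energy per particle is
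\[
 e_0=\frac12\int_0^\infty\Bigl(\vartheta(\alpha)-\frac1\alpha\Bigr)\frac{\dd\alpha}{\sqrt\alpha},
 \qquad \vartheta(\alpha)=\sum_{b\in\A\setminus\{0\}}g_\alpha(b).
\]
Writing $\nabla^2$ for the Hessian, the dynamical matrix is the $2\times2$ matrix
\[
 D(k)=\sum_{b\in\A\setminus\{0\}}(1-\cos2\pi k\cdot b)\,\nabla^2|b|^{-1},\qquad k\in\BZ .
\]
It is non-negative (Lemma~\ref{lem:symbols}), and we set
\[
 \cW=\frac14\int_\BZ\bigl(\tr\sqrt{D(k)}\bigr)^2\dd k .
\]

\begin{theorem}[Ground state energy]\label{thm:energy}
As $\nu\to0$, the lower and the upper limit of $E_N(\nu)/N$ as $N\to\infty$ are both equal to
\[
 e_0+\cW\,\ell^2+o(\ell^2).
\]
\end{theorem}

Multiplying by $\ell$ converts to the units of Eq.~\eqref{eq:lg}. The decimals in that equation are the published evaluations~\cite{bm,lg} of our two coefficients; we do not use them.

A \emph{copy} of $\A$ is its image under a rigid motion. For $\delta<d/4$, we say that $X$ is \emph{$\delta$-close} to a copy $\Gamma$ in a region if every site of $\Gamma$ in the region has exactly one particle at distance less than $\delta$, and every particle in the region has a site at distance less than $\delta$.

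\begin{theorem}[Crystallization]\label{thm:order}
Consider a low filling sequence with $\la V\ra/N\to e_0$. Let $X$ have density $|\Psi|^2$ and let $x$ be an independent, uniformly distributed point of $\T_N$. For all $r>0$ and $\delta\in(0,d/4)$, the probability that $X$ is $\delta$-close to some copy of $\A$ in the disk of radius $r$ around $x$ tends to one.
\end{theorem}

By Theorem~\ref{thm:energy}, this applies to ground states when the thermodynamic limit is taken first. The next theorem describes their fluctuations. For a function $w$ on $(0,\infty)$ let
\begin{gather*}
 W_w(X)=\frac N2\int_0^\infty\bigl(\E_\alpha(X)-\vartheta(\alpha)\bigr)w(\alpha)\dd\alpha,\qquad
 D_w=\int_0^\infty D_\alpha\,w(\alpha)\dd\alpha,\\
 D_\alpha(k)=\sum_{b\in\A}(1-\cos2\pi k\cdot b)\,\nabla^2g_\alpha(b).
\end{gather*}
Thus $W_w$ is a pair observable minus its value in the perfect lattice.

\begin{theorem}[Pair correlations]\label{thm:pair}
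Consider a low filling sequence with $\la V\ra/N=e_0+\cW\ell^2+o(\ell^2)$. For every continuous real $w$ with compact support in $(0,\infty)$,
\[
 \frac{\la W_w\ra}{N\ell^2}\to\frac12\int_\BZ\tr\bigl(D_w\,(\IW)^{-1}\bigr)\dd k,
 \qquad \IW=\frac{2\sqrt D}{\tr\sqrt D}.
\]
\end{theorem}

The right-hand side is what the harmonic approximation gives for displacements with covariance $\ell^2(\IW)^{-1}$. This is the covariance in the state of Lam and Girvin.

We turn to Laughlin's function. Let $G^0_N$ be the periodic logarithmic potential, $-\Delta G_N^0=2\pi(\delta_0-1/N)$. We call a state \emph{of Laughlin type}, with exponent $q\in[0,1/\nu]$, if
\begin{equation}\label{eq:type}
 |\Psi(X)|^2=F_0(x_1+\cdots+x_N)\,\prod_jF_1(x_j)\,\prod_{i<j}\exp\bigl(-2q\,G^0_N(x_i-x_j)\bigr)
\end{equation}
for some smooth functions $F_0,F_1\geq0$ on $\T_N$. Laughlin's functions on the torus~\cite{hr} have $q=p=1/\nu$ and $F_1=1$. Inserting quasi-holes into a Laughlin function with exponent $q<1/\nu$ produces a factor $F_1$ that vanishes at their positions. We impose no condition on these positions, and they may depend on $N$ and $\nu$.

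The dynamical matrix of the logarithmic plasma, suitably normalized, is
\[
 \IL(k)=\mathbf 1+\frac1\pi\sum_{b\in\A\setminus\{0\}}\cos(2\pi k\cdot b)\,\nabla^2\log|b|,
\]
with convergence in $L^2(\BZ)$. It is also non-negative. For $\theta\in[0,1]$ let
\[
 I_\theta=(1-\theta)\mathbf 1+\theta\IL,\qquad
 c(\theta)=\sup_{\eta>0}\ \frac12\int_\BZ\tr\bigl(D\,(I_\theta+\eta)^{-1}\bigr)\dd k .
\]

\begin{theorem}[Laughlin states]\label{thm:laughlin}
For every low filling sequence of states of Laughlin type with $q\nu\to\theta$,
\[
 \liminf\frac1{\ell^2}\Bigl(\frac{\la V\ra}N-e_0\Bigr)\geq c(\theta).
\]
Moreover, $\min_{0\leq\theta\leq1}c(\theta)>\cW$.
\end{theorem}

\begin{cor}[End of the Laughlin series]\label{cor:end}
There are $\nu_0,\kappa>0$ such that for every rational $\nu<\nu_0$ and all sufficiently large $N$, every state of Laughlin type satisfies
\[
 \la V\ra\geq E_N(\nu)+\kappa\,\nu N .
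\]
In particular this holds for Laughlin's function at filling factor $1/p$ when $p>1/\nu_0$.
\end{cor}

\section{The classical energy}\label{sec:classical}

\subsection{Gaussian decomposition}

Our main external input is the following theorem. Its proof is computer-assisted and has been formalized in Lean.

\begin{theorem}[{\cite[Theorem 1.1]{oai}}, Gaussian case]\label{thm:oai}
Let $\mathcal C\subset\R^2$ be locally finite, let $\mathcal C_R$ be its part in the disk of radius $R$ around the origin, and assume $|\mathcal C_R|/(\pi R^2)\to1$. Then for every $\alpha>0$,
\[
 \liminf_{R\to\infty}\frac1{|\mathcal C_R|}\sum_{x,y\in\mathcal C_R,\ x\neq y}g_\alpha(x-y)\geq\vartheta(\alpha).
\]
\end{theorem}

Applied to periodic configurations, it gives $\E_\alpha(X)\geq\vartheta(\alpha)$. By continuity this also holds when some particles coincide. Hence
\begin{equation}\label{eq:drop}
 0\leq W_w\leq W_{w'}\quad\text{if }0\leq w\leq w',\qquad V-Ne_0=W_{\alpha^{-1/2}} .
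\end{equation}
This way of passing from Gaussians to the Coulomb potential is taken from~\cite{ck,ps}. For us it has a further use: in a lower bound we may discard small and large $\alpha$, which removes both the tail and the singularity of the potential.

\subsection{Dynamical matrices}

For $k$ with rational coordinates in a basis of $\A^*$, and $e\in\R^2$, the displacement $a\mapsto a+s\,e\cos(2\pi k\cdot a)$ turns $\A$ into a periodic configuration of density one. The second derivative of its Gaussian energy at $s=0$ is a positive multiple of $e\cdot D_\alpha(k)e$. Theorem~\ref{thm:oai} and continuity in $k$ therefore give
\[
 D_\alpha(k)\geq0\qquad(\alpha>0,\ k\in\BZ).
\]
The matrices $D_\alpha(k)$ are covariant under the rotation by $\pi/3$. If a symmetric matrix function has this covariance, its integral over $\BZ$ is a multiple of $\mathbf 1$.

\begin{lemma}\label{lem:symbols}
We have
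\begin{equation}\label{eq:mix}
 D=\int_0^\infty D_\alpha\frac{\dd\alpha}{\sqrt\alpha},\qquad
 \IL=\frac1{2\pi}\int_0^\infty D_\alpha\frac{\dd\alpha}\alpha .
\end{equation}
Both matrices are bounded and non-negative, $\tr\IL=2$, and $D(k)$ is invertible for almost every $k$. For small $k$ and some $c>0$,
\begin{equation}\label{eq:smallk}
 D(k)=4\pi^2\frac{kk\tp}{|k|}+O(|k|^2),\quad
 \IL(k)=2\frac{kk\tp}{|k|^2}+O(|k|^2),\quad D(k)\geq c|k|^2 .
\end{equation}
\end{lemma}

\begin{proof}
For $\alpha\geq1$ the definition gives $D_\alpha(k)=O(|k|^2e^{-c\alpha})$. For $\alpha\leq1$ we use Poisson summation,
\begin{align*}
 D_\alpha(k)&=\frac{4\pi^2}\alpha\sum_{h\in\A^*}\Bigl((k+h)(k+h)\tp e^{-\pi|k+h|^2/\alpha}-hh\tp e^{-\pi|h|^2/\alpha}\Bigr)\\
 &=\frac{4\pi^2}\alpha\,kk\tp e^{-\pi|k|^2/\alpha}+O(|k|^2e^{-c/\alpha}).
\end{align*}
The second line holds because the sum over $h\neq0$ is smooth, even, and zero at $k=0$. Integrating over $\alpha$, we see that the right-hand sides of~\eqref{eq:mix} are bounded and have the expansions in~\eqref{eq:smallk}.

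The first identity in~\eqref{eq:mix} follows by termwise integration. The second integral has, at $b\neq0$, the Fourier coefficient
\[
 -\frac1{2\pi}\int_0^\infty\nabla^2g_\alpha(b)\frac{\dd\alpha}\alpha=\frac1\pi\nabla^2\log|b| ,
\]
which is traceless. So the trace of the second integral is constant in $k$, and it equals $2$ by the expansion at $k=0$. By covariance the Fourier coefficient at $b=0$ is $\mathbf 1$. This proves~\eqref{eq:mix}.

For the lower bound, expand the cosine in $D_\alpha$. Averaging a polynomial of degree at most four over the six rotations of $\A$ is the same as averaging it over all rotations. For a unit vector $e$ this gives
\[
 e\cdot D_\alpha(k)e\geq\pi^3\alpha|k|^2\sum_{b\in\A}|b|^2\bigl(\pi\alpha|b|^2-2\bigr)g_\alpha(b)+O(|k|^4),
\]
uniformly for $\alpha\in[1,2]$. Every term with $b\neq0$ is positive, since $\pi d^2>2$. Hence $\int_1^2D_\alpha\dd\alpha\geq c|k|^2$ for small $k$. The determinant of this integral is real analytic in $k$, so it vanishes only on a null set. As $\sqrt2\,D$ dominates the integral, the remaining claims follow.
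\end{proof}

\begin{prop}\label{prop:strict}
We have $\min_{0\leq\theta\leq1}c(\theta)>\cW$.
\end{prop}

\begin{proof}
The function $c$ is a supremum of continuous functions, so it attains its minimum. It is therefore enough to treat one $\theta$ at a time. For a matrix $I>0$, the Cauchy--Schwarz inequality gives $(\tr\sqrt D)^2\leq\tr I\,\tr(DI^{-1})$. Since $\tr I_\theta=2$,
\begin{equation}\label{eq:cs}
 \lim_{\eta\downarrow0}\ \tfrac12\tr\bigl(D(I_\theta+\eta)^{-1}\bigr)\geq\tfrac14\bigl(\tr\sqrt D\bigr)^2 .
\end{equation}
We show that this is strict for all small $k\neq0$. By~\eqref{eq:smallk}, the right-hand side is $\pi^2|k|(1+o(1))$. If $\theta<1$, the left-hand side is $2\pi^2|k|/(1+\theta)+O(|k|^2)$, which is larger. If $\theta=1$, then $\IL(k)$ has an eigenvalue $O(|k|^2)$, while $D(k)\geq c|k|^2$. The left-hand side then stays away from zero as $k\to0$. Integration over $\BZ$ concludes the proof.
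\end{proof}

\subsection{Local order}

The next proof uses only that $|\Psi|^2$ is a probability density. It is a probabilistic form of the uniqueness of the classical minimizer; compare~\cite{fp}.

\begin{proof}[Proof of Theorem~\ref{thm:order}]
The function $\la\E_\alpha\ra$ is decreasing in $\alpha$, it lies above the continuous function $\vartheta$, and $\int(\la\E_\alpha\ra-\vartheta(\alpha))\alpha^{-1/2}\dd\alpha\to0$. Hence $\la\E_\alpha\ra\to\vartheta(\alpha)$ for every $\alpha>0$. These functions are Laplace transforms of the distributions of squared pair distances. By the continuity theorem for Laplace transforms, the following holds for every small $\eps>0$. The number $M$ of ordered pairs at distance less than $d-\eps$ has mean $o(N)$, and the number of ordered pairs at distance at most $d+\eps$ has mean $6N+o(N)$.

Call a particle \emph{crowded} if another particle is closer than $d-\eps$. There are at most $M$ crowded particles. We claim that, for each $\rho$, at most $C_\rho M$ pairs at distance $\leq\rho$ have a crowded member. Tile the torus with congruent cells of diameter between $d/4$ and $d/2$. A cell contains at most one particle that is not crowded, which takes care of the mixed pairs. If $n_c$ is the number of crowded particles in the cell $c$, the other pairs number at most
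\[
 C_\rho\sum_cn_c^2=C_\rho\sum_c\bigl(n_c+n_c(n_c-1)\bigr)\leq2C_\rho M .
\]

For small $\eps$, a particle that is not crowded has at most six non-crowded neighbors within distance $d+\eps$. Call it \emph{regular} if it has exactly six. By the claim and the count of pairs above, the expected number of particles that are not regular is $o(N)$. Using the claim again, the expected number of particles that have a non-regular particle within distance $r+10$ is $o(N)$.

Let $0<\delta'\leq\delta$. If $\eps$ is small enough, and all particles within distance $r+10$ of $x_i$ are regular, then $X$ is $\delta'$-close to a copy of $\A$ in the disk of radius $r+3$ around $x_i$. This follows by compactness. Indeed, in a limit with $\eps=0$, distances are at least $d$ and every point is surrounded by a regular hexagon of side $d$. Adjacent hexagons fit together into a piece of a copy of $\A$, and this leaves no room for further points.

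The Voronoi cells of such particles $x_i$ are disjoint and have area at least $1-C\delta'$. Every point $x$ in one of them has the property in the theorem. The probability in question is therefore at least $1-C\delta'-o(1)$, and $\delta'$ is arbitrary.
\end{proof}

\section{Fisher information}\label{sec:fisher}

\subsection{Finitely many sites}

Let $S$ be a set of $n$ sites of a copy of $\A$, and let $\Omega\subset\R^{2n}$ be the product of the open disks of radius $\delta<d/4$ around them. Consider a probability density on $\Omega$ of the form
\begin{equation}\label{eq:P}
 P=|f|^2\exp\Bigl(-\frac1{2\ell^2}\sum_{a\in S}|z_a|^2\Bigr),\qquad f\text{ entire}.
\end{equation}
Let $\chi\in C_c^\infty(\Omega)$ be a product of translates of one fixed function, with $0\leq\chi\leq1$ and $\chi=1$ on the product of the disks of radius $\delta/2$. The function $\psi=\chi\sqrt P$ is Lipschitz. We set
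\[
 t=\int\psi^2\leq1,\qquad I=4\ell^2\int\nabla\psi\,(\nabla\psi)\tp .
\]
The non-negative $2n\times2n$ matrix $I$ is a localized Fisher information matrix. Its $2\times2$ blocks are written $I_{ab}$. Let $J$ be the rotation by $\pi/2$, applied at every site.

\begin{lemma}\label{lem:fisher}
With error terms that depend only on $n$ and $\delta$,
\begin{equation}\label{eq:fisher}
 I=-\ell^2\int\psi^2\,\nabla^2\log P+O(\ell^2),\qquad I+J\tp IJ=2t\,\mathbf 1+O(\ell^2).
\end{equation}
Here the Hessian is taken pointwise, outside the zero set of $P$. In particular $\|I\|\leq2+O(\ell^2)$ and $\tr I_{aa}=2t+O(\ell^2)$.
\end{lemma}

\begin{proof}
The zero set of $P$ is a null set. Outside of it, $\nabla P(\nabla P)\tp/P=\nabla^2P-P\,\nabla^2\log P$, and the left-hand side is bounded on $\Omega$ by~\eqref{eq:P}. We expand $\nabla\psi$ and integrate the derivatives of the smooth function $P$ by parts. This gives
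\[
 I=-\ell^2\int\psi^2\,\nabla^2\log P+\ell^2\int P\,\bigl(4\nabla\chi(\nabla\chi)\tp-\nabla^2(\chi^2)\bigr),
\]
which is the first formula. Locally, $\log|f|^2$ is the real part of a holomorphic function, so its Hessian $M$ satisfies $J\tp MJ=-M$. The second formula follows because $-\ell^2\nabla^2\log P=\mathbf 1-\ell^2M$.
\end{proof}

We use the Cram\'er--Rao inequality in the following form.

\begin{lemma}\label{lem:cr}
Let $F:\Omega\to\R^{2n}$ be the gradient of a smooth function, and let $H>0$ and $B$ be constant symmetric matrices. Then
\[
 \frac12\int P\;F\cdot H^{-1}F\geq\ell^2\Bigl(\int\psi^2\tr(B\,\nabla F)-\frac12\tr(BHB\,I)\Bigr).
\]
\end{lemma}

\begin{proof}
With $\zeta=-2\ell^2B\nabla\psi$ we have $\frac12\psi^2F\cdot H^{-1}F\geq\psi F\cdot\zeta-\frac12\zeta\cdot H\zeta$. Integrate, using $\psi^2\leq P$ on the left and an integration by parts in the first term on the right.
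\end{proof}

\subsection{Large sets of sites}

A bounded, even, real $2\times2$ matrix function $T(k)$ on $\BZ$ defines a bounded operator on square summable displacements of $\A$, with blocks
\[
 T_{ab}=\int_\BZ T(k)\cos\bigl(2\pi k\cdot(a-b)\bigr)\dd k .
\]
Products of functions correspond to products of operators. We carry these operators over to copies of $\A$ by rotation, and write $T_S$ for the matrix $(T_{ab})_{a,b\in S}$. Note that $(D_w)_S$ is the Hessian of the lattice energy with respect to the particles in $S$, all others being fixed.

Let $S$ be the set of sites in a square, or in a parallelogram of fixed shape, of side $L\to\infty$. Since the kernel of $T'$ is square summable, $\sum_{a\in S,\,b\notin S}|T'_{ba}|^2=o(n)$. In the Hilbert--Schmidt norm we therefore have
\begin{equation}\label{eq:toeplitz}
 \|(TT')_S-T_ST'_S\|_{\mathrm{HS}}=o(\sqrt n),\qquad
 \tr(T_ST'_S)=n\int_\BZ\tr(TT')\dd k+o(n),
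\end{equation}
uniformly in the position and orientation of the lattice.

\section{Lower bounds}\label{sec:lower}

Throughout this section we consider a low filling sequence with $\la V\ra/N\to e_0$, and $o(1)$ refers to the limit along this sequence. In Sects.~\ref{sec:squares} and~\ref{sec:cond} we fix $\eps>0$ and a continuous $w\geq0$ with compact support in $(0,\infty)$. Let $v=\int g_\alpha w(\alpha)\dd\alpha$ and let $v_N$ be its periodization. Then
\[
 W_w(X)=\sum_{i<j}v_N(x_i-x_j)+\const
\]
is smooth and non-negative. The first three derivatives of $v_N$ are bounded by $Ce^{-|x|}$, where $|x|$ is the distance on the torus, and they converge to those of $v$ uniformly on bounded sets.

\subsection{Relaxation in squares}\label{sec:squares}

Place $(1+o(1))N/(L+s)^2$ squares $Q$ of side $L$ in $\T_N$, at mutual distance at least $s$. The width $s\geq1$ of the corridors will depend only on $w$ and $\eps$.

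To each square we attach a copy $\Gamma$ of $\A$ that depends only on the particles at distance greater than one from $Q$. Fix a point at distance five from $Q$. Among those particles, let $y_1$ be the one closest to this point, and let $y_2\neq y_1$ be the one closest to $y_1$. Ties have probability zero. Let $\Gamma$ be the copy of $\A$ that contains $y_1$ and has a nearest neighbor direction pointing to $y_2$. Put $S=\Gamma\cap Q$, so that $n=|S|=L^2+O(L)$.

Given $\delta\in(0,d/4)$ and $R\geq10$, we call $Q$ \emph{good} if
\begin{itemize}
 \item[(i)] $X$ is $\delta$-close to $\Gamma$ in the region $\dist(\cdot,Q)\leq R+1$;
 \item[(ii)] $\displaystyle\sum_{j:\ \dist(x_j,Q)\geq R}e^{-\dist(x_j,Q)}\leq\delta$.
\end{itemize}
In a good square we label by $x_a$ the particle near $a\in S$. We call $Q$ \emph{very good} if in addition $|x_a-a|<\delta/2$ for all $a\in S$.

\begin{lemma}\label{lem:good}
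If $R$ is large enough, depending on $L$, $s$ and $\delta$, the expected fraction of squares that are not very good is at most $\delta+o(1)$.
\end{lemma}

\begin{proof}
Add the sums in (ii) over all squares. Each particle contributes at most $C_Le^{-R/2}$. So for large $R$ the fraction of squares that violate (ii) is at most $\delta$, for every $X$.

Let $r=2L+2R+10$ and let $\delta'>0$ be small. By Theorem~\ref{thm:order}, all but an expected fraction $o(1)$ of the squares contain a point around which $X$ is $\delta'$-close to some copy $\Gamma'$, up to distance $r$. Then $y_1$ and $y_2$ are within $\delta'$ of neighboring sites of $\Gamma'$. Hence $\Gamma$ and $\Gamma'$ differ by at most $C_r\delta'$ in that disk. For small $\delta'$ this gives (i) and $|x_a-a|<\delta/2$.
\end{proof}

We fix $R$ as in the lemma, and so large that the sites of $\Gamma$ at distance at least $R-1$ from $Q$ also satisfy the bound in (ii). For a good square, let
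\[
 F_Q=(\nabla_{x_a}W_w)_{a\in S},\qquad H_Q=(D_w)_S+\eps .
\]
Thus $-F_Q$ is the vector of forces, and $H_Q\geq\eps$. We write $\nabla F_Q$ for the derivative of $F_Q$ with respect to $(x_a)_{a\in S}$.

\begin{lemma}\label{lem:relax}
Let $s$ be large enough, depending on $w$ and $\eps$. For every $L$, all sufficiently small $\delta$, and all sufficiently large $N$,
\begin{equation}\label{eq:relax}
 W_w(X)\geq\frac12\sum_{Q\text{ good}}F_Q\cdot H_Q^{-1}F_Q .
\end{equation}
Moreover $\|\nabla F_Q-(D_w)_S\|\leq C\delta$ in every good square, with $C$ independent of $\delta$.
\end{lemma}

\begin{proof}
Constants in this proof may depend on $w$, $\eps$ and $L$, but not on $\delta$. In a perfect lattice the forces vanish and the Hessian is $(D_w)_S$. By (i), (ii) and the decay of the derivatives of $v_N$, a good square satisfies
\[
 |F_Q|\leq C\delta,\qquad\|\nabla F_Q-(D_w)_S\|\leq C\delta
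\]
for large $N$. Let $\xi$ be the displacement that equals $H_Q^{-1}F_Q$ on the particles $x_a$ of each good square, and zero on all other particles. It displaces no particle by more than $C\delta$.

Consider the Hessian of $W_w$ with respect to the displaced particles, at any point of the segment from $X$ to $X-\xi$. Its block for a good square is still within $C\delta$ of $(D_w)_S$, and $C\delta\leq\eps/2$ for small $\delta$. The entries that link different squares are bounded by a constant times $e^{-|a-a'|}$, where the constant depends only on $w$. The sites involved are $d$-separated within each square, and $|a-a'|\geq s$. By the Schur test, these entries form a matrix of norm at most $\eps/2$ if $s$ is large, whatever the value of $L$.

The Hessian is therefore bounded above by $\bigoplus_QH_Q$. Taylor's formula and~\eqref{eq:drop} give
\[
 0\leq W_w(X-\xi)\leq W_w(X)-\frac12\sum_{Q\text{ good}}F_Q\cdot H_Q^{-1}F_Q .\qedhere
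\]
\end{proof}

\subsection{Conditioning on the exterior}\label{sec:cond}

Fix a square $Q$. We first condition on the particles at distance greater than one from $Q$. This determines $\Gamma$, $S$, and the disks of radius $\delta$ around the sites of $S$. We then condition on the configuration $Y$ outside these disks, and on the event that each disk contains exactly one particle. Whether $Q$ is good is now determined by $Y$. The conditional density of $(x_a)_{a\in S}$ on $\Omega$ is proportional to $|\Psi((x_a),Y)|^2$, so it has the form~\eqref{eq:P}. Let $t$ and $I$ be the corresponding quantities from Sect.~\ref{sec:fisher}.

We call an error \emph{negligible} if, after division by $n$, it tends to zero uniformly over good $Y$ when we take three limits in this order: along the low filling sequence, then $\delta\to0$, then $L\to\infty$.

\begin{prop}\label{prop:master}
Let $B(k)$ be a bounded, even, real symmetric matrix function and let $K=B(D_w+\eps)B$. Suppose that there is a number $\tau$ such that
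\begin{equation}\label{eq:tau}
 \tr(K_S\,I)=t\,n\,\tau+\text{negligible}.
\end{equation}
Then
\[
 \liminf\frac{\la W_w\ra}{N\ell^2}\geq\int_\BZ\tr(BD_w)\dd k-\frac\tau2 .
\]
\end{prop}

\begin{proof}
Call the right-hand side $\gamma$. We may assume $\gamma>0$. Apply Lemma~\ref{lem:cr} to the conditional density, with $F_Q$, $H_Q$ and $B_S$. By Lemma~\ref{lem:relax} and~\eqref{eq:toeplitz},
\[
 \int\psi^2\tr(B_S\nabla F_Q)=t\,n\int_\BZ\tr(BD_w)\dd k+\text{negligible}.
\]
By~\eqref{eq:toeplitz}, $B_SH_QB_S$ differs from $K_S$ by $o(\sqrt n)$ in Hilbert--Schmidt norm. By Lemma~\ref{lem:fisher}, $\|I\|\leq3$ for small $\ell$. So $\tr(B_SH_QB_S\,I)-\tr(K_SI)$ is negligible. Altogether, for good $Y$, the conditional expectation of $\frac12F_Q\cdot H_Q^{-1}F_Q$ is at least
\[
 \ell^2\,(t\,n\,\gamma+\text{negligible}).
\]
The number $t$ is at least the conditional probability that $Q$ is very good. Now take expectations in~\eqref{eq:relax} and use Lemma~\ref{lem:good}. Since $n/(L+s)^2\to1$ as $L\to\infty$, the claim follows.
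\end{proof}

\subsection{Arbitrary states}

\begin{prop}\label{prop:lower}
For every continuous $w$ with $0\leq w(\alpha)\leq C\alpha^{-1/2}$,
\[
 \liminf\frac{\la W_w\ra}{N\ell^2}\geq\frac14\int_\BZ\bigl(\tr\sqrt{D_w}\bigr)^2\dd k .
\]
\end{prop}

\begin{proof}
By~\eqref{eq:drop} and monotone convergence, we may assume that $w$ has compact support. In Prop.~\ref{prop:master} choose
\[
 B=\beta\,(D_w+\eps)^{-1/2},\qquad\beta(k)=\tfrac12\tr\bigl(D_w(D_w+\eps)^{-1/2}\bigr).
\]
Then $K=\beta^2\mathbf 1$, so $K_S$ commutes with $J$. By~\eqref{eq:fisher},
\[
 \tr(K_SI)=\tfrac12\tr\bigl(K_S(I+J\tp IJ)\bigr)=t\tr K_S+O(\ell^2).
\]
Hence~\eqref{eq:tau} holds with $\tau=2\int\beta^2\dd k$. Since $\tr(BD_w)=2\beta^2$, we obtain the lower bound $\int\beta^2\dd k$. As $\eps\downarrow0$, $\beta$ increases to $\frac12\tr\sqrt{D_w}$.
\end{proof}

\subsection{States of Laughlin type}

\begin{proof}[Proof of Theorem~\ref{thm:laughlin}]
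The strict inequality is Prop.~\ref{prop:strict}. For the lower bound we may pass to a subsequence that realizes the lower limit. If that limit is infinite there is nothing to prove, and otherwise $\la V\ra/N\to e_0$. So the previous subsections apply. Let $w$ be continuous with compact support and $0\leq w\leq\alpha^{-1/2}$.

We compute the off-diagonal blocks of $I$ from~\eqref{eq:fisher} and~\eqref{eq:type}. The factor $F_1$ does not contribute to them. For $a\neq b$, outside the zero set of $P$,
\[
 -\ell^2\,\nabla_{x_a}\nabla_{x_b}\log P=-2q\ell^2\,\nabla^2G^0_N(x_a-x_b)-\ell^2\,(\nabla^2\log F_0)(x_1+\cdots+x_N).
\]
We have $2q\ell^2\to\theta/\pi$, and $-\nabla^2G_N^0\to\nabla^2\log|\cdot|$ locally uniformly away from the origin. The last term is the same for all pairs $a\neq b$. Therefore
\begin{equation}\label{eq:off}
 I_{ab}=t\,(I_\theta)_{ab}+Z+O(\delta)+o(1)\qquad(a\neq b),
\end{equation}
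with a $2\times2$ matrix $Z$ that does not depend on $a$ and $b$.

For any matrix $T$ on $S$ we have $\|\sum_{a\neq b}T_{ab}\|\leq2n\|T\|$, as one sees by testing with constant vectors. Both $I$ and $I_\theta$ are bounded. Summing~\eqref{eq:off} over $a\neq b$ thus gives $\|Z\|\leq C/n+O(\delta)+o(1)$, with $C$ independent of $L$.

Now choose $B=(I_\theta+\eta)^{-1}$ with $\eta>0$. By the same bound, $\sum_{a\neq b}\tr(K_{ba}Z)$ is negligible. We know little about the diagonal blocks $I_{aa}$, but only their traces matter. Indeed, $K$ is covariant under the rotation by $\pi/3$, so $K_{aa}$ is a multiple of $\mathbf 1$, and
\[
 \tr I_{aa}=2t+O(\ell^2)=t\tr(I_\theta)_{aa}+O(\ell^2).
\]
It follows that $\tr(K_SI)=t\tr\bigl(K_S(I_\theta)_S\bigr)+\text{negligible}$. By~\eqref{eq:toeplitz}, the hypothesis~\eqref{eq:tau} holds with
\[
 \tau=\int_\BZ\tr(KI_\theta)\dd k\leq\int_\BZ\tr\bigl(B(D_w+\eps)\bigr)\dd k,
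\]
where we used $BI_\theta B\leq B$. Prop.~\ref{prop:master} and~\eqref{eq:drop} give
\[
 \liminf\frac{\la V\ra-Ne_0}{N\ell^2}\geq\frac12\int_\BZ\tr\bigl((D_w-\eps)(I_\theta+\eta)^{-1}\bigr)\dd k .
\]
Let $\eps\downarrow0$, then $w\uparrow\alpha^{-1/2}$, and finally $\eta\downarrow0$.
\end{proof}

\section{The trial state}\label{sec:upper}

It remains to prove the following upper bound. We use the Gaussian state of~\cite{lg}, cut into finite blocks so that the particle statistics can be handled uniformly in $N$.

\begin{prop}\label{prop:upper}
We have $\displaystyle\limsup_{\nu\to0}\ \ell^{-2}\Bigl(\limsup_{N\to\infty}E_N(\nu)/N-e_0\Bigr)\leq\cW$.
\end{prop}

\subsection{One block}

In this subsection the particles are distinguishable and $\ell=1$. For $\eta\in(0,1)$ let
\[
 I^\eta(k)=\frac{2(\sqrt D+\eta)}{\tr(\sqrt D+\eta)} .
\]
This matrix is bounded below by a positive constant, it has trace $2$, and
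\[
 \frac12\int_\BZ\tr\bigl(D(I^\eta)^{-1}\bigr)\dd k\leq\frac14\int_\BZ(\tr\sqrt D+2\eta)\tr\sqrt D\dd k\leq\cW+C\eta .
\]
Let $S$ be a parallelogram of $n$ sites of $\A$. The blocks of $\mathbf 1-I^\eta_S$ are symmetric and traceless. Hence $u\cdot(\mathbf 1-I^\eta_S)u$ is the real part of a holomorphic quadratic form in the displacements $u=(u_a)\in\C^n$. So the Gaussian density proportional to $\exp(-\frac12u\cdot I^\eta_Su)$ is the squared modulus of an even function in the lowest Landau level. Its covariance satisfies $(I^\eta_S)^{-1}\leq((I^\eta)^{-1})_S$, by the Schur complement formula. Since $D_S\geq0$, Eq.~\eqref{eq:toeplitz} shows that for large $S$
\[
 \frac1{2n}\tr\bigl(D_S\,(I^\eta_S)^{-1}\bigr)\leq\cW+2C\eta .
\]

Expand this Gaussian function in products of the orthonormal orbitals $e_m(z)\propto z^me^{-|z|^2/4}$. Keep only the terms with all $m<m_0$, and normalize. The Gaussian has finite mean angular momentum, so the second moments converge as $m_0\to\infty$. We obtain a unit vector $\Theta_S\in(\C^{m_0})^{\otimes S}$ that describes an even function. Its displacements have mean zero and a covariance $C_S$ with
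\begin{equation}\label{eq:block}
 \frac1{2n}\tr(D_SC_S)\leq\cW+3C\eta .
\end{equation}
From now on $\eta$, $S$ and $m_0$ are fixed, and constants may depend on them.

\subsection{Filling the torus}

We need a lattice that fits on $\T_N$. The integer $2\times2$ matrices of determinant $N$, divided by $\sqrt N$, become dense in $\mathrm{SL}_2(\R)$ as $N\to\infty$. This is a consequence of the equidistribution of Hecke points~\cite{cou}. Write $\Lambda=h\Z^2$ and $\A=g\Z^2$ with $g,h\in\mathrm{SL}_2(\R)$, and choose such matrices with $M_N/\sqrt N\to g^{-1}h$. Then $\A_N=\sqrt N\,hM_N^{-1}\Z^2$ has covolume one, contains $\sqrt N\Lambda$, and converges to $\A$. It gives $N$ sites on $\T_N$, whose energy $V(\A_N)/N$ tends to $e_0$. (When $\Lambda=\A$ and $N$ is a square we can simply take $\A_N=\A$.)

Cover all but $O(\sqrt N)$ of these sites with disjoint blocks that have the same lattice coordinates as $S$, up to translation. Let $\Theta$ be the tensor product of the vectors $\Theta_S$ over the blocks, with $m=0$ on the remaining sites.

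Let $\varphi_{a,m}$ be the magnetic translate of $\ell^{-1}e_m(z/\ell)$ to the site $a$. Its phase factor does not depend on $m$. We periodize these functions with the magnetic translations by $\sqrt N\Lambda$. For small $\ell$ and large $N$, the Gram matrix of the periodized functions differs from the identity by entries bounded by $Ce^{-c/\ell^2}e^{-3|a-b|}$. By the binomial series, its inverse square root satisfies the same bound with $e^{-2|a-b|}$. Symmetric orthonormalization therefore yields orthonormal functions $\tilde\varphi_{a,m}$ in the lowest Landau level of $\T_N$ such that
\begin{equation}\label{eq:lowdin}
 |\tilde\varphi_{a,m}(x)-\varphi_{a,m}(x)|\leq Ce^{-c/\ell^2}e^{-|x-a|}
\end{equation}
in the Voronoi cell of the period lattice centered at $a$. The constants do not depend on $N$. Define
\[
 \Xi\bigl((x_a)_a\bigr)=\sum_{(m_a)}\Theta_{(m_a)}\prod_a\tilde\varphi_{a,m_a}(x_a),
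\]
and let $\Psi$ be $(N!)^{-1/2}$ times the signed (for bosons, unsigned) sum of $\Xi$ over all permutations of the variables. Orbitals at different sites are orthogonal, so $\Psi$ is normalized.

\begin{proof}[Proof of Prop.~\ref{prop:upper}]
By scaling, $G_N(x)=N^{-1/2}G_1(x/\sqrt N)$, and $G_1(x)-|x|^{-1}$ is smooth near the origin. Hence
\begin{equation}\label{eq:G}
 |\nabla^jG_N(x)|\leq C|x|^{-1-j}\quad(0\leq j\leq3),\qquad\nabla^2G_N(x)\to\nabla^2|x|^{-1},
\end{equation}
with convergence uniform on compact sets that avoid the origin.

By orthogonality, the energy of $\Psi$ is the expectation of $V$ under $|\Xi|^2$, plus one exchange term for each pair of sites $a\neq b$. An exchange term is a bounded combination of integrals of $G_N(x-y)$ against products of an orbital at $a$ and an orbital at $b$, in each of the two variables. By~\eqref{eq:lowdin} and~\eqref{eq:G} it is at most $Ce^{-c/\ell^2}e^{-|a-b|}$. So the exchange terms add up to $O(Ne^{-c/\ell^2})$.

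Under $|\Xi|^2$, write $x_a=a+u_a$. The joint density of $(x_a,x_b)$ is given by the reduced density matrix of $\Theta$ on these two sites, and it is at most
\[
 \sum_m|\tilde\varphi_{a,m}(x_a)|^2\sum_m|\tilde\varphi_{b,m}(x_b)|^2 .
\]
By~\eqref{eq:lowdin}, the mean of $|u_a|^3$ is $O(\ell^3)$. Up to $O(e^{-c/\ell^2})$, the mean of $u_au_b\tp$ is $\ell^2(C_S)_{ab}$ when $a$ and $b$ lie in the same block, and zero when $a\neq b$ do not.

Expand $G_N(a-b+u_a-u_b)$ to second order in $u_a-u_b$. The linear terms cancel in the sum over pairs, because $G_N$ is even and the sites form a group. When $|u_a-u_b|\leq|a-b|/2$, the remainder is at most $C|u_a-u_b|^3|a-b|^{-4}$. The complementary event contributes at most $Ce^{-c/\ell^2}e^{-|a-b|/4}$ to the expected remainder, by the bound on the joint density and the local integrability of $G_N$. All remainders together thus contribute $O(N\ell^3)$.

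The quadratic terms are summable by~\eqref{eq:G}, uniformly in $N$. Dominated convergence gives
\[
 \limsup_{N\to\infty}\frac{E_N(\nu)}N\leq e_0+\frac{\ell^2}{2n}\tr(D_SC_S)+O(\ell^3).
\]
We conclude with~\eqref{eq:block}, letting first $\nu\to0$ and then $\eta\to0$.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
The upper bound is Prop.~\ref{prop:upper}. If the lower bound failed, there would be a low filling sequence with $e_0\leq\la V\ra/N\leq e_0+(\cW-\eta)\ell^2$ for some $\eta>0$. This contradicts Prop.~\ref{prop:lower} with $w=\alpha^{-1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pair}]
For small real $\sigma$, the weight $\alpha^{-1/2}+\sigma w$ is non-negative, and Prop.~\ref{prop:lower} applies to it. Subtracting the assumed asymptotics of $\la V\ra$, we get
\[
 \liminf\ \sigma\,\frac{\la W_w\ra}{N\ell^2}\geq\frac14\int_\BZ\Bigl(\bigl(\tr\sqrt{D+\sigma D_w}\bigr)^2-\bigl(\tr\sqrt D\bigr)^2\Bigr)\dd k .
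\]
Since $-CD\leq D_w\leq CD$, the integrand is bounded by a constant times $|\sigma|$. Where $D$ is invertible, its derivative at $\sigma=0$ is
\[
 \tr\sqrt D\;\tr(D^{-1/2}D_w)=2\tr\bigl(D_w(\IW)^{-1}\bigr).
\]
Divide by $\sigma$ and let $\sigma\to0$ from either side.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor:end}]
Choose $\kappa>0$ with $2\pi\kappa<\min_\theta c(\theta)-\cW$, so that $\kappa\nu=2\pi\kappa\ell^2$. Suppose that no $\nu_0$ works. Then there are arbitrarily small $\nu$ at which the inequality fails for arbitrarily large $N$. By Prop.~\ref{prop:upper}, we can select a low filling sequence of states of Laughlin type with
\[
 \la V\ra/N\leq e_0+\bigl(\cW+2\pi\kappa+o(1)\bigr)\ell^2 .
\]
Along a subsequence $q\nu$ converges, and we have a contradiction to Theorem~\ref{thm:laughlin}.
\end{proof}

\end{document}
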